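# Learning an Adversary with Memory for Secret Communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** Secret-key agreement is studied against an active adversary that controls the channel or the devices of the legitimate parties, and whose actions may depend on the entire past. It is shown that memory never makes secrecy impossible: the key capacity against attacks with memory is positive if and only if it is positive against memoryless attacks. This holds for arbitrary interactive protocols and for quantum side information of arbitrary dimension. In particular, device-independent key distribution, including advantage distillation, tolerates as much noise under sequential coherent attacks as under collective attacks. The main tool is a de Finetti theorem that does not restrict the dimension of the side information. For classical channels, the worst-case price of memory is determined up to a constant. A memoryless capacity $C$ guarantees the rate $C^2/(4\log|\mathcal X|)$, and for some channels no protocol exceeds $10\,C^2/\log|\mathcal X|$. There is no loss if the adversary reacts only to its own observations.

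## I. Introduction

The classical results on wiretap coding [1], [2] and on key agreement by public discussion [3], [4] assume that the eavesdropper's channel is known and memoryless. Two lines of work have sought to remove these assumptions.

The first lets the adversary choose the state of the channel [5], [6]. Tahmasbi, Bloch, and Yener [7] showed that a transmitter that monitors the channel can learn the frequency of the states, and can then achieve the secrecy rate that it would have chosen with hindsight. Their state sequence is fixed in advance. They point out that an adversary reacting to its observations would create memory, which their scheme does not handle.

The second is device-independent key distribution, in which the adversary builds the devices and secrecy is inferred from the observed statistics alone [8]. Entropy accumulation [9] extends security from memoryless ("collective") attacks to attacks with memory, provided that announcements reveal nothing about earlier rounds. The two-way protocols that tolerate more noise need not have this property. Advantage distillation was analyzed for collective attacks in [10], and the extension of that analysis is posed as an open problem in [11], [12]. Sandfuchs and Wolf [13] showed that the difficulty is real: a device can encode past secrets in the outputs that the parties later discuss.

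Both lines lead to the same question. If the statistics that the parties learn guarantee secrecy against a memoryless adversary, do they guarantee it against an adversary with memory? We show that they do, whatever the protocol. We also show that the *rate* does not survive in general, and we find the worst-case loss for classical channels.

The closest work is that of Sandfuchs and Renner [14]. They discard most rounds at random and prove that an entropy bound $h$ for *one round* then accumulates at a rate of order $h^2$. Our scheme also samples rounds, an idea that goes back to [15], [16]. However, a general protocol processes $m$ rounds jointly. Treating such a block as one round in [14, Theorem 2.1] requires a bound against attacks with memory *inside the block*, and a collective analysis does not provide one. The usual quantum de Finetti theorem [17] does not help, because the dimension is unbounded, and the device-independent versions in [18] do not reduce to collective attacks. Lemma 1 below supplies the missing step. Particular two-way procedures are treated by a different method in [19]. To our knowledge, neither a reduction for all protocols nor a converse showing that the quadratic loss is unavoidable was known.

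Section II presents the models and the results. Section III contains the achievability proofs and Section IV the converse. Section V discusses what remains open. The de Finetti lemma is proved in the Appendix.

## II. Problem Formulation and Main Results

### A. Notation

Logarithms are to base 2, and $\ln$ is the natural logarithm. Alphabets are finite. Quantum systems have finite but arbitrary dimension. We write $\|\cdot\|$, $\|\cdot\|_1$, $\|\cdot\|_2$ for the operator, trace, and Hilbert–Schmidt norms. The *distance* between two states is half the trace norm of their difference, and $u$ is a uniform state. We use four known facts.

**(F1) Leftover hashing** [20]. Let $K$ be classical, and let $\rho_{KE}$ be a possibly subnormalized state with $\rho_{KE}\le 2^{-h}\,\mathbb 1\otimes\sigma_E$ for some state $\sigma_E$. Then a public two-universal hash of $K$ to $k$ bits is within distance $2^{(k-h)/2}$ of being uniform and independent of $E$ and of the hash function. The largest such $h$ is the min-entropy. It is additive on product states, is at most $\mathbb H(K|E)$, and equals minus the logarithm of the guessing probability [21].

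**(F2) Substate theorem** [22]. For states $\rho,\sigma$ and $\epsilon\in(0,1)$, some state $\rho'$ within distance $\sqrt\epsilon$ of $\rho$ satisfies $\rho'\le(1-\epsilon)^{-1}2^{(\mathbb D(\rho\Vert\sigma)+1)/\epsilon}\sigma$.

**(F3) Multivariate Golden–Thompson inequality** [23]. There is a probability density $b$ on $\mathbb R$ such that, for all Hermitian $H_1,\dots,H_4$,
$$\operatorname{Tr}e^{H_1+\dots+H_4}\le\int b(t)\,\big\|e^{(1+it)H_1/2}\cdots e^{(1+it)H_4/2}\big\|_2^2\,dt .$$

**(F4) Continuity** [24]. The entropy $\mathbb H(X|E)$ is uniformly continuous in the state, with a modulus that depends only on $|\mathcal X|$.

### B. Problem Formulation and Main Results

In each of $N$ rounds, Alice obtains $A_j$ and Bob obtains $B_j$. These include any inputs that they chose at random. We write $X_j=(A_j,B_j)\in\mathcal X$ and $d=\log|\mathcal X|$. After the last round, the adversary Eve holds a system $E$. An *attack* is the resulting state $\rho_{X^NE}$. A distribution $P$ on $\mathcal X$ describes the statistics at which the parties wish to operate.

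**Definition 1.** In an $(N,r)$ protocol, Alice and Bob use their data, private randomness, and an authenticated public channel. They produce a transcript $T$ and keys $K,\hat K\in\{0,1\}^r$. The *error* is $\mathbb P(K\ne\hat K)$ when $X^N\sim P^{\otimes N}$. The *leakage* under an attack is the distance between $\rho_{KTE}$ and $u_K\otimes\rho_{TE}$. A rate $R$ is achievable against a family of attacks if there are $(N,r_N)$ protocols with $\liminf r_N/N\ge R$ whose error and worst-case leakage tend to zero.

Secrecy is required under every attack, whatever its statistics. A protocol that aborts is covered by letting Alice output a fresh uniform string.

*General model.* Let $\mathcal Q$ be a set of single-round states $\tau_{XF}$, where $F$ is any quantum system. We assume that $\mathcal Q$ is convex and closed under applying a completely positive map to $F$ and normalizing.

- A *memoryless attack* is $\tau^{\otimes N}$ with $\tau\in\mathcal Q$.
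- An *attack with memory* is any $\rho_{X^NE}$ such that, for every $j$, the state of $X_j$ with side information $F=(X^{j-1},E)$ belongs to $\mathcal Q$.

In the device-independent setting, $\mathcal Q$ consists of the states obtained when two devices share a quantum state with $F$, receive independent uniform inputs, and measure locally. Consider devices that are used sequentially, keep any memory, communicate between rounds, and receive systems from Eve, but send nothing to her. Everything that Eve sends can be prepared in advance. Just before round $j$, the devices therefore share some state with $(X^{j-1},E)$, so they implement an attack with memory.

*Wiretap model.* Here everything is classical. In round $j$, a state $S_j$ is selected and $(X_j,Z_j)$ is drawn from a fixed channel $W(x,z|S_j)$. Eve has a private seed $\Omega$ and holds $E=(\Omega,Z^N)$. The channel of [7] has this form once the input distribution is fixed, with $A_j$ containing the input and the monitored signal.

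- In a *memoryless attack*, the states are i.i.d. and $\Omega=S^N$.
- In an *adaptive attack*, $S_j$ is any function of $(\Omega,Z^{j-1})$.
- In an *attack with memory*, $S_j$ is any function of $(\Omega,Z^{j-1},X^{j-1})$, provided that the marginal $W(z|S_j)$ is determined by $(\Omega,Z^{j-1})$.

The last condition prevents $Z$ from serving as a direct link that carries $X^{j-1}$ to Eve.

In either model, $C_{\rm iid}$ and $C_{\rm mem}$ denote the suprema of the rates achievable against memoryless attacks and against attacks with memory. Memoryless attacks are a special case, so $C_{\rm mem}\le C_{\rm iid}$.

**Theorem 1 (Memory does not destroy secrecy).** *In the general model, suppose that some $(m,1)$ protocol has error at most $1/20$ and leakage at most $1/20$ under all memoryless attacks. Then*
$$C_{\rm mem}\ge\frac1{1000\,m^3d}.$$
*In particular, $C_{\rm mem}>0$ if and only if $C_{\rm iid}>0$.*

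**Theorem 2 (Classical rates).** *In the wiretap model,*
$$\frac{C_{\rm iid}^2}{4d}\le C_{\rm mem}\le C_{\rm iid}.$$
*The capacity against adaptive attacks equals $C_{\rm iid}$.*

**Theorem 3 (Converse).** *For every $n\ge4$ and every prime $q\ge2^n$, there is a channel with $C_{\rm iid}=\log q$, $d=(2n+2)\log q$, and*
$$C_{\rm mem}\le\frac{10\,C_{\rm iid}^2}{d}.$$

Collective analyses usually take the form of an entropy bound, to which Theorem 1 applies as follows.

**Corollary 1.** *In the general model, let $P$ lie in the relative interior of $\{\tau_X:\tau\in\mathcal Q\}$. Suppose that an $m$-round protocol satisfies $\mathbb H(K|TE)-\mathbb H(K|T\hat K)\ge c>0$ under all memoryless attacks with $\tau_X=P$. Then $C_{\rm mem}>0$.*

For example, [10] obtains such a bound for repetition-code advantage distillation, for depolarizing noise up to about $9.1\%$. Depolarized correlations lie in the relative interior, because the uniform distribution does. That threshold, and any improvement of it obtained in the same way, therefore holds against attacks with memory.

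**Remark 1.** The protocols that we construct are reliable for every individual sequence $x^N$ whose type is within $N^{-1/3}$ of $P$. Whatever the data, Bob accepts a wrong key with vanishing probability. The parties can also *learn* $P$ from a finite list, by revealing $\sqrt N$ random rounds and running the protocol designed for the closest candidate. The proof of Lemma 2 tolerates these $o(N)$ revealed bits, so the leakages of the candidate protocols simply add.

**Remark 2.** In the device-independent setting, Theorem 1 also covers memoryless protocols that choose their inputs privately and adaptively. The parties run such a protocol on recorded rounds as if the recorded inputs were the requested ones, and then announce whether they were. This event has a fixed positive probability. Conditioned on it, the run has exactly the law of the adaptive protocol. Repeating on fresh rounds gives a protocol as in Definition 1, with nearly the same error and leakage.

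## III. Proofs of Theorems 1 and 2: Achievability Scheme

After the last round, the parties draw blocks of $m$ random positions and run a memoryless protocol on each block. To analyze one block, we give Eve the data of all the others. The proof then has three parts.

- Section III-A shows that a random block is nearly as secure as $m$ independent copies of one random round, taken from a slightly reweighted state.
- Section III-B turns the security of each block into the security of a long key.
- Sections III-C and III-D show that this random round remains close to a permitted attack.

### A. A de Finetti Lemma

For a state $\rho_{X^NE}$, let $\rho^{(m)}$ be the state of $(X_{J_1},\dots,X_{J_m})$ with side information $(J_1,\dots,J_m,E)$. The positions $J_l$ are independent and uniform on $\{1,\dots,N\}$.

**Definition 2.** Consider a sequence of states $\rho_{X^NE}$ with $N\to\infty$.

- A *disclosure of size $\lambda$* adds to $E$ some independent classical randomness and a string $Y$. The string is a function of $X^N$ and of this randomness, and takes at most $2^\lambda$ values.
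- A *tilt* is a state $\sigma=\Gamma\rho\Gamma^\dagger/\operatorname{Tr}\Gamma\rho\Gamma^\dagger$, where $\|\Gamma\|=O(1)$ and the denominator is bounded away from zero. Moreover, $\Gamma$ is a sum of $N^{O(1)}$ terms $f(X^N)\otimes G$ with $|f|\le1$ and $\|G\|=O(1)$. If $E$ is classical, $\Gamma$ is also diagonal, so that $\sigma\le O(1)\rho$.

Fix a randomized map from $\mathcal X^m$ to a pair $(T,\kappa)$, where $\kappa$ is a bit. For a state $\tau_{X^mF}$, let $\tau^{t,k}$ be the subnormalized state of $F$ on the event $(T,\kappa)=(t,k)$. Define the *bias*
$$\beta(\tau)=\sum_t\|\tau^{t,0}-\tau^{t,1}\|_1 .$$
Given $(T,F)$, the bit $\kappa$ can be guessed with probability exactly $(1+\beta)/2$.

**Lemma 1.** *Let $\rho$ be any sequence of states on $X^NE$ with $\beta(\rho^{(m)})\to\beta_0$, and let $\epsilon>0$. Along a subsequence, there are a disclosure of $\rho$ of size $O(\sqrt N)$ and a tilt $\sigma$ of the disclosed state such that*
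$$\beta\big((\sigma^{(1)})^{\otimes m}\big)\ge\beta_0^2-\epsilon .$$

*Proof.* See the Appendix. ∎

### B. Description and Analysis of the Scheme

Let $\mathcal G$ be a set of single-round states. We say that $\mathcal G$ *absorbs* $\ell>0$ if the distance from $\sigma^{(1)}$ to $\mathcal G$ tends to zero whenever $\sigma$ is a tilt of a disclosure, of size $\ell N+o(N)$, of a sequence of attacks with memory.

**Lemma 2.** *If $\mathcal G$ absorbs $\ell$ and $R>0$ is achievable against $\{\tau^{\otimes N}:\tau\in\mathcal G\}$, then $C_{\rm mem}\ge R\ell/d$.*

*Proof.* Fix a small $\epsilon>0$. Take an $(m,r)$ protocol with $r/m\ge R-\epsilon$ and $r\ge3/\sqrt\epsilon$, whose error and leakage against $\mathcal G$ are at most $\epsilon$.

*1) Encoding.* Alice announces $L=\lfloor\ell N/(md)\rfloor$ blocks, each consisting of $m$ independent uniform positions. The parties run the protocol on every block with fresh randomness. Let $\mathbf K$ be the concatenation of Alice's $L$ keys.

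*2) Secrecy of each bit.* Fix a block and a bit of its key. Give Eve the positions and data of all other blocks. This is a disclosure of size at most $\ell N$, and it lets her simulate the transcripts and keys of those blocks.

Let $\kappa$ be the chosen bit, and let $T$ consist of the block's transcript and its earlier key bits. Then $\beta(\tau^{\otimes m})\le2\epsilon$ for all $\tau\in\mathcal G$. Suppose that the actual bias tends to $\beta_0$ along some sequence of attacks. Lemma 1 and absorption give $\beta_0^2\le2\epsilon$. Hence the bias is at most $\sqrt{2\epsilon}+o(1)$, uniformly over attacks.

By (F1), the conditional entropy of the bit is at least $1-\log(1+\beta)$, which exceeds $1-3\sqrt\epsilon$ for large $N$. The chain rule gives
$$\mathbb H(\mathbf K\,|\,\text{Eve's view})\ge Lr(1-3\sqrt\epsilon).\tag{1}$$

*3) Reliability.* Suppose that the type of $x^N$ is within $N^{-1/3}$ of $P$. Under $P^{\otimes N}$ this holds with probability tending to one. The data of a block are i.i.d. according to this type, so its two keys differ with probability at most $2\epsilon$ for large $N$. By Markov's inequality, at most $\sqrt\epsilon L$ blocks are wrong, except with probability $2\sqrt\epsilon$.

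This leaves Bob at most $2^{L(1+\sqrt\epsilon r)}$ candidates for $\mathbf K$. Alice sends a two-universal hash of $\lceil L(2+\sqrt\epsilon r)\rceil$ bits. Bob selects a matching candidate, or announces that there is none. Whatever the data, a wrong candidate matches with probability at most $2^{-L}$.

*4) Privacy amplification.* Let $V$ be Eve's view, including these last messages. By (1), for large $N$,
$$\mathbb D(\rho_{\mathbf KV}\Vert u\otimes\rho_V)=Lr-\mathbb H(\mathbf K|V)\le5\sqrt\epsilon Lr .$$
Apply (F2) with parameter $\epsilon^{1/4}$ and dephase $\mathbf K$. This gives a state within distance $\epsilon^{1/8}$ whose min-entropy is at least $Lr(1-5\epsilon^{1/4})-O(1)$. By (F1), hashing $\mathbf K$ to $\lfloor Lr(1-6\epsilon^{1/4})\rfloor$ bits leaves leakage at most $2\epsilon^{1/8}+o(1)$. Letting $\epsilon\to0$ slowly with $N$ gives the rate $R\ell/d$. ∎

### C. The General Model

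**Lemma 3.** *Let $\sigma$ be a tilt of a disclosure, of size $\ell N+o(N)$, of attacks with memory. Then $\sigma^{(1)}$ is within distance $\sqrt{\ell\ln2/2}+o(1)$ of $\mathcal Q$.*

*Proof.* Include the independent randomness in the attack $\rho$. The disclosed state is at most $2^{\ell N+o(N)}\rho\otimes u_Y$. Write $\Gamma=\sum_if_i\otimes G_i$. Since $X^N$ is classical, the Cauchy–Schwarz inequality gives
$$\sigma\le2^{\ell N+o(N)}\omega,\qquad\omega\propto\sum_iG_i(\rho\otimes u_Y)G_i^\dagger .$$
The state $\omega$ is an attack with memory, because it is obtained from $\rho$ by a completely positive map on Eve's side. Also $\mathbb D(\sigma\Vert\omega)\le\ell N+o(N)$.

Let $E$ now denote Eve's whole system. For $X=X_j$ and $F=(X^{j-1},E)$, define, in nats,
$$c_j=\mathbb D(\sigma_{XF}\Vert\omega_{XF})-\mathbb D(\sigma_F\Vert\omega_F).$$
The sum telescopes, so $\sum_jc_j\le(\ell N+o(N))\ln2$.

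Restrict $F$ to the support of $\omega_F$, and set
$$\Lambda_t=\sigma_F^{(1+it)/2}\omega_F^{-(1+it)/2},\qquad\tau_j=\int b(t)\,\Lambda_t\,\omega_{XF}\,\Lambda_t^\dagger\,dt .$$
This is a completely positive map on $F$ applied to $\omega_{XF}$, and $\operatorname{Tr}\tau_j=1$. Hence $\tau_j\in\mathcal Q$.

For Hermitian $\Theta$, the Gibbs variational principle and (F3) give
$$\operatorname{Tr}\sigma_{XF}\Theta-c_j\le\ln\operatorname{Tr}e^{\Theta+\ln\sigma_F-\ln\omega_F+\ln\omega_{XF}}\le\ln\operatorname{Tr}\tau_je^{\Theta}.$$
If $\sigma_F$ or $\omega_{XF}$ is singular, add $\eta\mathbb 1$ inside its logarithm and let $\eta\to0$.

Let $\Delta_j$ be the distance between $\sigma_{XF}$ and $\tau_j$, and let $\Pi$ be a projector with $\operatorname{Tr}(\sigma_{XF}-\tau_j)\Pi=\Delta_j$. Take $\Theta=4\Delta_j\Pi$. Hoeffding's lemma bounds the right-hand side by $4\Delta_j\operatorname{Tr}\tau_j\Pi+2\Delta_j^2$, so $2\Delta_j^2\le c_j$. Finally, discard $X^{j-1}$, append the label $j$, and average over $j$. These operations preserve $\mathcal Q$, and the claim follows from the concavity of the square root. ∎

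*Proof of Theorem 1.* Let $\mathcal G$ be the set of states within distance $\eta=1/(20m)$ of $\mathcal Q$. By Lemma 3, $\mathcal G$ absorbs $\ell=\eta^2$.

Under $\tau^{\otimes m}$ with $\tau\in\mathcal G$, Eve guesses the key bit with probability at most $1/2+1/20+m\eta=0.6$. Hence $k$ independent runs give min-entropy at least $k\log(1/0.6)>0.736k$. Under $P$, the bits disagree independently, each with probability at most $1/20$. The binary entropy of $1/20$ is below $0.287$, so a hash of $0.287k$ bits corrects the errors with probability tending to one.

By (F1), the rate $0.4/m$ is achievable against $\mathcal G$. Lemma 2 gives $C_{\rm mem}\ge0.4\eta^2/(md)=1/(1000m^3d)$. If $C_{\rm iid}>0$, the first key bit of a sufficiently long protocol satisfies the hypothesis. ∎

*Proof of Corollary 1.* Let $\tau\in\mathcal Q$ have marginal within $\zeta$ of $P$. Since $P$ is in the relative interior, mixing $\tau$ with weight $O(\zeta)$ of another element of $\mathcal Q$ makes its marginal exactly $P$. By (F4), for small $\zeta$, the entropy $\mathbb H(K|TE)$ under $\tau^{\otimes m}$ exceeds the value of $\mathbb H(K|T\hat K)$ under $P$ by at least $c/2$.

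The parties reveal $\sqrt N$ rounds and abort unless their type is within $\zeta/2$ of $P$. They run the block protocol on the remaining rounds, and then apply Slepian–Wolf coding and (F1). The error term of the asymptotic equipartition property [25] is bounded in terms of the alphabet of $K$ alone, so secrecy is uniform in $\tau$. Thus $C_{\rm iid}>0$, and Theorem 1 applies. ∎

### D. The Wiretap Model

*Proof of Theorem 2.* Assume $C_{\rm iid}>0$, set $\ell=C_{\rm iid}/2$, and fix a small $\zeta>0$. Let $\mathcal G$ consist of the laws of $(X,F)$ that extend to a law of $(S,Z,X,F)$ such that $(X,Z)$ given $S$ has law $W$ and
$$\mathbb I(X;F|S,Z)\le\ell+\zeta .$$

*1) Absorption.* Let $V$ consist of $E$ and the randomness of the disclosure. The product $\prod_jW(z_j|s_j)$ is determined by $V$, so
$$\rho(x^N|v)=\prod_jW(x_j|s_j,z_j).$$
Let $\sigma\le c\rho$ be a tilt of the disclosed state. Under $\sigma$, put $(S,Z,X)=(S_J,Z_J,X_J)$ and $F=(J,V,Y)$. The pair $(S,Z)$ is a function of $(J,V,X^{J-1})$. Therefore
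$$\begin{aligned}N\,\mathbb I(X;F|S,Z)&\le\mathbb E_\sigma[-\log\rho(X^N|V)]-\mathbb H(X^N|V,Y)\\&=\mathbb E_\sigma\log\frac{\sigma(X^N|V)}{\rho(X^N|V)}+\mathbb H(Y|V)\le\log c+\ell N+o(N).\end{aligned}$$

Under $\rho$, the average
$$\frac1N\sum_j\big(\mathbb 1\{(S_j,X_j,Z_j)=(s,x,z)\}-\mathbb 1\{S_j=s\}W(x,z|s)\big)\tag{2}$$
has martingale-difference terms, so its second moment is at most $1/N$. It therefore also tends to zero under $\sigma$. Thus the law of $(S,X,Z)$ is within $o(1)$ of $\sigma_S\times W$. Replace it by $\sigma_S\times W$, keeping the conditional law of $F$. By (F4), the result lies in $\mathcal G$ for large $N$. Hence $\mathcal G$ absorbs $\ell$.

*2) Rate against $\mathcal G$.* Take an $(m,r)$ protocol with leakage at most $\epsilon$ under memoryless attacks. Let $\tau\in\mathcal G$ and $D=(S^m,Z^m)$. The information density of $\mathbb I(X;F|S,Z)$ has variance bounded in terms of $|\mathcal X|$ alone. By Chebyshev's inequality,
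$$\tau(F^m|X^m,D)\le2^{m(\ell+2\zeta)}\tau(F^m|D),$$
except with probability $O(1/m)$, uniformly in $\tau$. The leakage bound implies $\tau(K|T,D)\le2^{1-r}$, except with probability $2\epsilon$.

Restricted to these two events, the law of $(K,T,D,F^m)$ is at most $2^{1-r+m(\ell+2\zeta)}\tau(t,D)\,\tau(f^m|D)$. By (F1), the rate $C_{\rm iid}-\ell-3\zeta$ is achievable against $\mathcal G$. Lemma 2 and $\zeta\to0$ give $C_{\rm mem}\ge C_{\rm iid}^2/(4d)$.

*3) Adaptive attacks.* Use the scheme of Lemma 2 with $L=\lfloor N/m\rfloor$ disjoint blocks, chosen by a uniform permutation. Given $E$ and the permutation, the $X_j$ are independent with laws $W(\cdot|S_j,Z_j)$. The bias of a key bit is thus the expectation of a fixed $[0,1]$-valued function of the $m$ pairs $(S_j,Z_j)$ in its block.

By (2), the law of these pairs is within $o(1)$ of a mixture of their laws under memoryless attacks. The bias is therefore at most $2\epsilon+o(1)$, and (1) holds. Steps 3 and 4 of Lemma 2 are unchanged, since $m$ samples without replacement are within $o(1)$ of i.i.d. samples. The rate tends to $C_{\rm iid}$. It cannot be larger, because memoryless attacks are adaptive. ∎

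## IV. Proof of Theorem 3: Converse

The state is a pair $S=(U,V)\in\mathbb F_q^n\times\mathbb F_q^n$, and Eve has no output $Z$. The channel draws a uniform $a\in\mathbb F_q$ and delivers
$$A=(U,a),\qquad B=(V,b),\qquad b=a+\langle U,V\rangle .$$
Let $P$ correspond to uniform states. If Bob announces $V$, then $b$ is a perfect key against memoryless attacks. Also $C_{\rm iid}\le\mathbb I(A;B|S)=\log q$ by [3], [4]. Hence $C_{\rm iid}=\log q$.

*The attack.* The seed assigns an independent uniform state $\Omega(c)$ to each string $c$ over $\mathbb F_q$ of length less than $N$. The adversary uses $S_j=\Omega(a^{j-1})$. Then $X^N\sim P^{\otimes N}$, while the states form a random tree code for the past symbols. We show that Eve decodes this code up to the point where the discussion becomes too sparse to generate much key.

Suppose that a rate $R>0$ is achievable, with keys of $r$ bits. Put $\Xi=(T,K,\hat K)$, $\theta=1/n$, and $\gamma=\sqrt N$. For any interactive protocol,
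$$\mathbb P(\Xi=\xi|X^N)=f_\xi(A^N)\,g_\xi(B^N)$$
for some nonnegative functions $f_\xi,g_\xi$. Let $p_j$ be the law of $\Xi$ given $X^j$. Let $\mu_j$ be its law given $X^j$ when the later $A$'s and $B$'s are replaced by independent uniform symbols. "With high probability" means with probability tending to one.

*1) An upper bound on $p_j/\mu_j$.* On $k$ rounds, the density of $P^{\otimes k}$ with respect to the uniform law is $\sum_{\lambda\in\mathbb F_q^k}\chi_\lambda$, where
$$\chi_\lambda=\exp\Big(\frac{2\pi i}q\sum_l\lambda_l\big(a_l-b_l+\langle U_l,V_l\rangle\big)\Big).$$
Let $\lambda$ have $w$ nonzero entries, and take expectations under the uniform law. The form $(f,g)\mapsto\mathbb E[f(A^k)g(B^k)\chi_\lambda]$ has norm at most $1$ on $L^1\times L^1$. By Parseval's identity, it has norm at most $q^{-nw/2}$ on $L^2\times L^2$. By Riesz–Thorin interpolation, its norm on $L^p\times L^p$ with $1/p=1-\theta$ is at most $q^{-w}$.

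Since $\sum_\lambda q^{-w}\le2^k$, applying this to $f_\xi^{1-\theta}$ and $g_\xi^{1-\theta}$ gives
$$\mathbb E\big[p_N(\xi)^{1-\theta}\,\big|\,X^j\big]\le2^N\mu_j(\xi)^{1-\theta}.$$
It follows that $p_j(\Xi)\,p_N(\Xi)^{-\theta}\mu_j(\Xi)^{\theta-1}$ has expectation at most $2^N$. By Markov's inequality and a union bound, with high probability, for all $j$,
$$(1-\theta)\log\frac{p_j(\Xi)}{\mu_j(\Xi)}\le N+\gamma+\theta\log\frac{p_N(\Xi)}{p_j(\Xi)}.\tag{3}$$

*2) Eve learns a prefix.* Let $\psi_j=q^{-j}p_j(T)$, and let $j^*\in\{0,\dots,N\}$ maximize $\psi_j$. Together with the seed, a string $c\in\mathbb F_q^j$ determines data $x^j(c)$. Eve gives it the weight $q^{-j}\mathbb P(T=t|X^j=x^j(c))$, evaluated at the observed transcript $t$. The true prefix has weight $\psi_j$.

Given $(X^N,T)$, the seed is still uniform off the true path. Consider the strings of length $j$ that first leave the path in round $i+1$. Their later states are fresh, and $\mathbb P(t|x^i,x')\le|\mathcal X|\,\mathbb P(t|x^i)$ for every possible $x'$. Their total weight therefore has conditional expectation at most $|\mathcal X|\psi_i$.

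At length $j^*$, the total weight thus has conditional expectation at most $(1+N|\mathcal X|)\psi_{j^*}$. With high probability, the true prefix carries a share of at least $2^{-\gamma}$ of it. Eve lists all strings that carry such a share at their own length. Her list has at most $(N+1)2^\gamma$ entries and determines $X^{j^*}$ among them with high probability.

*3) A lower bound on $p_{j^*}/\mu_{j^*}$.* We use a hypothesis test of the kind introduced in [26]. For each entry of the list, at most $2^{r-2\gamma}$ keys $k$ satisfy $\mu_j(K=k|T)>2^{2\gamma-r}$. Eve can compute all these keys, and they form a vanishing fraction of $\{0,1\}^r$. Secrecy and reliability then imply that, with high probability, $\Xi\in\mathcal D_{j^*}$, where
$$\mathcal D_j=\{(t,k,k):\mu_j(K=k|t)\le2^{2\gamma-r}\}.$$
Under $\mu_j$, the two keys are independent given $T$, so $\mu_j(\mathcal D_j)\le2^{2\gamma-r}$. The event that $\Xi\in\mathcal D_j$ and $p_j(\Xi)<2^{r-3\gamma}\mu_j(\Xi)$ therefore has probability at most $2^{-\gamma}$. By a union bound over $j$, with high probability,
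$$\log\frac{p_{j^*}(\Xi)}{\mu_{j^*}(\Xi)}\ge r-3\gamma.\tag{4}$$

*4) Conclusion.* For each $j$, the event that $K=\hat K$ and $p_j(\Xi)<2^{-r-\gamma}p_j(T)$ has probability at most $2^{-\gamma}$. Moreover, $p_N(\Xi)\le p_N(T)\le q^Np_{j^*}(T)$ by the choice of $j^*$. Hence, with high probability,
$$\log\frac{p_N(\Xi)}{p_{j^*}(\Xi)}\le N\log q+r+\gamma.\tag{5}$$
Substituting (4) and (5) in (3) gives $(1-2\theta)R\le1+\theta\log q$. Therefore
$$R\le\frac{n+\log q}{n-2}\le\frac{2\log q}{n-2}\le\frac{5\log q}{n+1}=\frac{10\,C_{\rm iid}^2}d .\qquad∎$$

## V. Discussion and Conclusion

Whether the learned statistics allow secret communication can be decided by considering memoryless adversaries only. The rate depends on what the adversary remembers. Memory of its own observations costs nothing. Memory of the legitimate parties' data can reduce the rate by a factor of order $C_{\rm iid}/d$, and for classical channels by no more.

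The example of Section IV also belongs to the general model, with $\mathcal Q=\{\sum_sW(\cdot|s)\otimes\tau_F^s\}$. The quadratic loss found in [14] is therefore unavoidable at that level of generality.

Several questions are not settled here. We have not proved the quadratic bound of Theorem 2 for quantum side information. Lemma 1 uses compactness, so our rates are explicit but our blocklengths are not. We assume an authenticated public channel, which [7] does not. Finally, we do not treat devices that receive all their inputs at once or that are reused in later sessions.

## Appendix: Proof of Lemma 1

Step 1 is a Hilbert-space form of the conditioning argument in [27], [28]. Step 2 is an approximate form of the commutation that underlies the structure of quantum Markov chains [29]. We do not need the state to be close to a Markov chain. We need only reproduce Eve's best observable. Throughout, $\mathbb E$ averages over independent uniform positions.

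### Step 1: The disclosure

For $s>0$, consider the operators on $X^NE$ that are diagonal in $X^N$, with the semi-inner product
$$\langle G,G'\rangle_s=\operatorname{Tr}G^\dagger(\rho G'+sG'\rho).$$
For a set $I$ of positions, let $V_j^x(I)$ be the orthogonal projection of $\mathbb 1\{X_j=x\}/(1+s)$ onto the operators that depend on $X^N$ only through $X_I$. Its block for $X_I=\mathbf y$ solves
$$\rho^{\mathbf y}V+sV\rho^{\mathbf y}=\rho^{\mathbf y,x},$$
where superscripts denote subnormalized states of $E$ on the indicated events.

Let $I_k$ consist of the first $k$ terms of an independent uniform sequence of positions. Then $\mathbb E\|V_J^x(I_k)\|_s^2$ is nondecreasing in $k$ and at most $1$. Choose $k$ uniformly in $\{0,\dots,\lceil\sqrt N\rceil-1\}$. By Pythagoras' theorem, for $l\le m$,
$$\mathbb E\|V_J^x(I_{k+l})-V_J^x(I_k)\|_s^2\le m/\sqrt N.\tag{6}$$

Disclose $k$, the positions, and $X_{I_k}$. This cannot decrease the bias. From now on, $\rho$ is the disclosed state and $\varrho$ is its marginal on Eve's system, which we restrict to the support of $\varrho$.

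Let $\mathbf y$ range over the values of the data at $l\le m$ fresh positions, and let $x$ refer to one more fresh position. Let $V$ solve $\varrho V+sV\varrho=\varrho^x$. By the Cauchy–Schwarz inequality,
$$\sum_{\mathbf y}\|\varrho^{\mathbf y}D^{\mathbf y}+sD^{\mathbf y}\varrho^{\mathbf y}\|_1\le\sqrt{1+s}\,\|D\|_s$$
for any operator $D$ with blocks $D^{\mathbf y}$. Applied to the difference in (6), this gives, for every fixed $s$,
$$\mathbb E\big\|\varrho^{\mathbf y,x}-\varrho^{\mathbf y}V-sV\varrho^{\mathbf y}\big\|_1\to0.\tag{7}$$

### Step 2: Different positions almost commute

For data $\mathbf x$ at any tuple of positions, put $M^{\mathbf x}=\varrho^{-1/2}\varrho^{\mathbf x}\varrho^{-1/2}$, so that $0\le M^{\mathbf x}\le\mathbb 1$. In an eigenbasis of $\varrho$, with eigenvalues $\lambda_a$, define
$$G[f]_{ab}=f\big(\ln(\lambda_a/\lambda_b)\big)\,G_{ab}.$$
If $f(\nu)=\int\hat f(t)e^{it\nu}dt$, then
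$$G[f]=\int\hat f(t)\,\varrho^{it}G\varrho^{-it}\,dt.\tag{8}$$
Put $\|G\|_\varrho=\|\varrho^{1/2}G\varrho^{1/2}\|_1$, and write $G\approx G'$ if $\mathbb E\|G-G'\|_\varrho\to0$.

Let $g_s(\nu)=1/(1+se^{-\nu})$ and $g=g_1$. For $0\le M\le\mathbb 1$ we have $\sum_{a,b}|M_{ab}|^2(\lambda_a+\lambda_b)\le2$. So, for $\|U\|\le1$,
$$\begin{aligned}\|U\,M[f]\|_\varrho&\le\|M[f]\varrho^{1/2}\|_2\le\sqrt2\,\sup|f|\sqrt{1-g},\\ \|M[f]\,U\|_\varrho&\le\|\varrho^{1/2}M[f]\|_2\le\sqrt2\,\sup|f|\sqrt g .\end{aligned}\tag{9}$$

The solution $V$ satisfies $\varrho^{1/2}V\varrho^{-1/2}=M^x[g_s]$ and $s\varrho^{-1/2}V\varrho^{1/2}=M^x[1-g_s]$. Thus (7) reads
$$M^{\mathbf y,x}\approx M^{\mathbf y}M^x[g_s]+M^x[1-g_s]M^{\mathbf y}.\tag{10}$$
Subtracting the case $s=1$ shows that the commutator of $M^{\mathbf y}$ and $M^x[g_s-g]$ is $\approx0$.

The functions $g_s-g$ span a dense subspace of $C_0(\mathbb R)$. Indeed, $g_s$ is a translate of $g$, so a finite measure annihilating all of them has zero convolution with $g'$. The Fourier transform of $g'$ is $\pi t/\sinh\pi t$, which never vanishes, so the measure is zero. By (9),
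$$\big[M^{\mathbf y},M^x[f]\big]\approx0\qquad\text{for all }f\in C_0(\mathbb R).\tag{11}$$

Let $\phi(\nu)=e^{-\alpha\nu^2}$. In (10) with $s=1$, replace $g$ by $\phi g$ and $1-g$ by $\phi(1-g)$. By (9), the error is at most $2\sqrt2\sup(1-\phi)\sqrt{g(1-g)}$, which vanishes as $\alpha\to0$. Using (11) to reorder the second term gives
$$\lim_{\alpha\to0}\limsup_N\mathbb E\big\|M^{\mathbf y,x}-M^{\mathbf y}M^x[\phi]\big\|_\varrho=0.\tag{12}$$

A *generator* at position $j$ is an operator $M_j^x[f]$ with $f(\nu)=e^{-\alpha\nu^2+\zeta\nu}$, where $\alpha>0$ and $\zeta\in\mathbb C$. A *local polynomial* is a noncommutative polynomial, independent of $N$, in generators at $J_1,\dots,J_m$.

By (8), generators have norm $O(1)$, and norm at most $1$ when $\zeta=0$. They are closed under adjoints and under $G\mapsto\varrho^zG\varrho^{-z}$ for $z\in\mathbb C$. Consequently, multiplying on either side by a local polynomial increases $\|\cdot\|_\varrho$ and $\|\cdot\,\varrho^{1/2}\|_2$ by at most a constant factor. We obtain two facts.

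**(a)** For every $\eta>0$, some product $\Pi^{\mathbf x}=M_{J_1}^{x_1}[\phi_1]\cdots M_{J_m}^{x_m}[\phi_m]$, which has norm at most $1$, satisfies
$$\limsup_N\mathbb E\|M^{\mathbf x}-\Pi^{\mathbf x}\|_\varrho\le\eta .$$
To see this, apply (12) $m$ times, choosing $\phi_m$ first, then $\phi_{m-1}$, and so on.

**(b)** The commutator $C$ of two generators at independent positions satisfies $\mathbb E\|C\varrho^{1/2}\|_2\to0$.

To see this, expand the first generator by (8). The norm $\|\cdot\|_\varrho$ is invariant under conjugation by $\varrho^{it}$, so (11) and dominated convergence give $C\approx0$. Then use $\|C\varrho^{1/2}\|_2^2\le\|\varrho^{1/2}C^\dagger\varrho^{-1/2}\|\,\|C\|_\varrho$.

### Step 3: Eve's observable is a local polynomial

Put $p_t(\mathbf x)=\mathbb P(T=t|\mathbf x)$ and $v_t(\mathbf x)=\mathbb E[(-1)^\kappa\mathbb 1\{T=t\}|\mathbf x]$. For Hermitian operators $G_t$, which may depend on the positions, define
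$$\Phi(G)=\mathbb E\sum_{t,\mathbf x}\operatorname{Tr}\varrho^{\mathbf x}\big(2v_t(\mathbf x)G_t-p_t(\mathbf x)G_t^2\big).$$
Let $\beta=\beta(\rho^{(m)})\ge\beta_0-o(1)$. The choice $G_t=\beta\operatorname{sign}\big(\sum_{\mathbf x}v_t(\mathbf x)\varrho^{\mathbf x}\big)$ gives $\Phi\ge\beta^2$.

Conversely, for any state on $m$ rounds, the corresponding functional is at most its bias. To check this, work in an eigenbasis of $G_t$ and use $2vz-pz^2\le v^2/p\le|v|$ for real $z$ and $|v|\le p$.

Give the Hermitian operators the inner product $\langle G,G'\rangle=\operatorname{Re}\operatorname{Tr}\varrho GG'$. Define $\mathcal T_{\mathbf x}$ by
$$\langle G',\mathcal T_{\mathbf x}G\rangle=\operatorname{Re}\operatorname{Tr}\varrho^{\mathbf x}G'G .$$
These maps are positive semidefinite and sum to the identity. With $\mathcal T_t=\sum_{\mathbf x}p_t(\mathbf x)\mathcal T_{\mathbf x}$ and $e_t=\sum_{\mathbf x}v_t(\mathbf x)\mathcal T_{\mathbf x}\mathbb 1$,
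$$\Phi(G)=\mathbb E\sum_t\big(2\langle G_t,e_t\rangle-\langle G_t,\mathcal T_tG_t\rangle\big).$$

Consider $G_t^{(n)}=\sum_{i<n}(1-\mathcal T_t)^ie_t$. An eigenvector of $\mathcal T_t$ with eigenvalue $\theta\in[0,1]$, along which $e_t$ has component $e$, contributes
$$e^2\,\frac{1-(1-\theta)^{2n}}\theta\ge\frac{e^2}{\theta+1/(2n)}=\max_z\Big(2ez-\theta z^2-\frac{z^2}{2n}\Big).$$
Comparing with the choice above gives $\Phi(G^{(n)})\ge\beta^2-O(1/n)$. The constant depends only on the number of values of $T$. Fix $n$ so that this loss is at most $\epsilon/4$.

We claim that $G_t^{(n)}$ can be approximated arbitrarily well by self-adjoint local polynomials, in the seminorm $\limsup_N(\mathbb E\langle\cdot,\cdot\rangle)^{1/2}$. Each $\mathcal T_{\mathbf x}$ is a contraction. By induction, it suffices to approximate $\mathcal T_{\mathbf x}G$ when $G$ is a self-adjoint local polynomial.

Put $G^+=\varrho^{1/2}G\varrho^{-1/2}$ and
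$$h(\nu)=\frac1{2\cosh(\nu/2)}=\int\frac{e^{it\nu}}{2\cosh\pi t}\,dt .$$
The equation defining $\mathcal T_{\mathbf x}G$ is $\varrho(\mathcal T_{\mathbf x}G)+(\mathcal T_{\mathbf x}G)\varrho=\varrho^{\mathbf x}G+G\varrho^{\mathbf x}$. Its solution is
$$\mathcal T_{\mathbf x}G=\big(M^{\mathbf x}G^++(M^{\mathbf x}G^+)^\dagger\big)[h].$$

Replace $M^{\mathbf x}$ by the product $\Pi^{\mathbf x}$ from (a). The error has the form $D[h]$, where $\|D\|\le4\|G^+\|$ and $\|D\|_\varrho\le2\|G\|\,\|M^{\mathbf x}-\Pi^{\mathbf x}\|_\varrho$. It satisfies
$$\langle D[h],D[h]\rangle=\tfrac12\operatorname{Tr}D[h]\,\varrho^{1/2}D\varrho^{1/2}\le\tfrac14\|D\|\,\|D\|_\varrho ,$$
whose expectation is $O(\eta)$ for large $N$.

What remains is $U[h]$ for a self-adjoint local polynomial $U$. By (8), the map $t\mapsto\varrho^{it}U\varrho^{-it}$ is bounded and Lipschitz in operator norm, uniformly in $N$. Riemann sums in (8) therefore approximate $U[h]$ by local polynomials, which proves the claim.

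Since $\Phi$ is Lipschitz on bounded sets, there are self-adjoint local polynomials $G_t$ with
$$\liminf_N\Phi(G)\ge\beta_0^2-\epsilon/2.\tag{13}$$

### Step 4: The tilt

Write
$$\Phi(G)=\mathbb E\operatorname{Tr}\rho\sum_{t,\mathbf x}\prod_l\mathbb 1\{X_{J_l}=x_l\}\,\big(2v_t(\mathbf x)G_t-p_t(\mathbf x)G_t^2\big).$$
The indicators commute with all generators, and $\varrho^{\mathbf x}\le\varrho$. By (b), exchanging two adjacent generators at independent positions changes such an expectation by $o(1)$.

Sort every word by the index $l$ of its position. The sorted expression is formally self-adjoint as an $m$-fold tensor, so it can be written as
$$\sum_{\mathbf i}c_{\mathbf i}\,w_{i_1}(J_1)\cdots w_{i_m}(J_m).$$
Here the $c_{\mathbf i}$ are real, and the $w_i(j)$ are finitely many self-adjoint polynomials in the generators and indicators at position $j$.

Put $O_i=\frac1N\sum_jw_i(j)$ and $\pi(z)=\sum_{\mathbf i}c_{\mathbf i}z_{i_1}\cdots z_{i_m}$. Since the positions are independent,
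$$\Phi(G)=\operatorname{Tr}\rho\,\pi(O)+o(1).\tag{14}$$

Now let $\sigma$ be any state on $X^NE$ that is classical on $X^N$. Given $m$ copies of $\sigma^{(1)}$, Eve can form the same polynomials $G_t$, letting the generators at $J_l$ act on the $l$-th copy. Different copies commute exactly, so the value of her functional is $\pi$ evaluated at the vector $(\operatorname{Tr}\sigma O_i)_i$. By the converse bound in Step 3,
$$\beta\big((\sigma^{(1)})^{\otimes m}\big)\ge\pi\big((\operatorname{Tr}\sigma O_i)_i\big).\tag{15}$$

It remains to choose $\sigma$. Pass to a subsequence along which $\operatorname{Tr}\rho\,k(O)$ converges for every real polynomial $k$. By (b), the limit does not depend on the order of the factors. It defines a real linear functional on commutative polynomials.

This functional is nonnegative on $k^2$ and on $(c^2-z_i^2)k^2$, where $c$ bounds every $\|O_i\|$. In the Hilbert space that it defines, multiplications by the $z_i$ are therefore commuting bounded self-adjoint operators. By the spectral theorem, the functional is integration against a compactly supported probability measure $\mu$.

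By (13) and (14), some $z^*$ in the support of $\mu$ satisfies $\pi(z^*)\ge\beta_0^2-\epsilon/2$. By the Weierstrass theorem, there are real polynomials $k$ with $\int k^2d\mu>0$ for which the mean of $k^2\mu/\int k^2d\mu$ is arbitrarily close to $z^*$. Choose one such that $\pi$ is at least $\beta_0^2-3\epsilon/4$ at this mean.

Let $\Gamma=k(O)$, with the factors in any fixed order. This operator is bounded, it is a sum of $N^{O(1)}$ terms of the form required in Definition 2, and $\operatorname{Tr}\Gamma\rho\Gamma^\dagger\to\int k^2d\mu>0$. If $E$ is classical, all generators are diagonal, and so is $\Gamma$. Thus $\Gamma$ defines a tilt $\sigma$. The vector $(\operatorname{Tr}\sigma O_i)_i$ converges to the chosen mean, and (15) completes the proof. ∎

## References

[1] A. D. Wyner, "The wire-tap channel," *Bell Syst. Tech. J.*, 1975.

[2] I. Csiszár and J. Körner, "Broadcast channels with confidential messages," *IEEE Trans. Inf. Theory*, 1978.

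[3] U. Maurer, "Secret key agreement by public discussion from common information," *IEEE Trans. Inf. Theory*, 1993.

[4] R. Ahlswede and I. Csiszár, "Common randomness in information theory and cryptography. I," *IEEE Trans. Inf. Theory*, 1993.

[5] Z. Goldfeld, P. Cuff, and H. Permuter, "Arbitrarily varying wiretap channels with type constrained states," *IEEE Trans. Inf. Theory*, 2016.

[6] E. Hänggi, I. Méndez Veiga, and L. Wang, "Security for adversarial wiretap channels," arXiv:2404.01760.

[7] M. Tahmasbi, M. R. Bloch, and A. Yener, "Learning an adversary's actions for secret communication," arXiv:1807.08670.

[8] S. Pironio *et al.*, "Device-independent quantum key distribution secure against collective attacks," *New J. Phys.*, 2009.

[9] F. Dupuis, O. Fawzi, and R. Renner, "Entropy accumulation," *Commun. Math. Phys.*, 2020.

[10] E. Y.-Z. Tan, C. C.-W. Lim, and R. Renner, "Advantage distillation for device-independent quantum key distribution," *Phys. Rev. Lett.*, 2020.

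[11] E. Y.-Z. Tan, "Prospects for device-independent quantum key distribution," arXiv:2111.11769.

[12] M. Stasiuk, N. Lütkenhaus, and E. Y.-Z. Tan, "Quantum Chernoff divergence in advantage distillation for quantum key distribution and device-independent quantum key distribution," arXiv:2212.06975.

[13] M. Sandfuchs and R. Wolf, "Coherent attacks are stronger than collective attacks on DIQKD with random postselection," arXiv:2306.07364.

[14] M. Sandfuchs and R. Renner, "Device-independent quantum key distribution secure against memory effects," arXiv:2612.45487.

[15] N. Nisan and D. Zuckerman, "Randomness is linear in space," *J. Comput. Syst. Sci.*, 1996.

[16] R. König and R. Renner, "Sampling of min-entropy relative to quantum knowledge," *IEEE Trans. Inf. Theory*, 2011.

[17] R. Renner, "Symmetry implies independence," arXiv:quant-ph/0703069.

[18] S. Jandura and E. Y.-Z. Tan, "De Finetti theorems for quantum conditional probability distributions with symmetry," arXiv:2108.08251.

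[19] X. Zhang, P. Zeng, T. Ye, H.-K. Lo, and X. Ma, "Quantum complementarity approach to device-independent security," arXiv:2111.13855.

[20] R. Renner, *Security of Quantum Key Distribution*, Ph.D. dissertation, ETH Zurich, 2005.

[21] R. König, R. Renner, and C. Schaffner, "The operational meaning of min- and max-entropy," *IEEE Trans. Inf. Theory*, 2009.

[22] R. Jain and A. Nayak, "Short proofs of the quantum substate theorem," arXiv:1103.6067, Theorem 1.

[23] D. Sutter, M. Berta, and M. Tomamichel, "Multivariate trace inequalities," *Commun. Math. Phys.*, 2017.

[24] A. Winter, "Tight uniform continuity bounds for quantum entropies," *Commun. Math. Phys.*, 2016.

[25] M. Tomamichel, R. Colbeck, and R. Renner, "A fully quantum asymptotic equipartition property," *IEEE Trans. Inf. Theory*, 2009.

[26] H. Tyagi and S. Watanabe, "Converses for secret key agreement and secure computing," *IEEE Trans. Inf. Theory*, 2015.

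[27] P. Raghavendra and N. Tan, "Approximating CSPs with global cardinality constraints using SDP hierarchies," in *Proc. SODA*, 2012.

[28] F. Brandão and A. Harrow, "Quantum de Finetti theorems under local measurements with applications," in *Proc. STOC*, 2013.

[29] P. Hayden, R. Jozsa, D. Petz, and A. Winter, "Structure of states which satisfy strong subadditivity of quantum entropy with equality," *Commun. Math. Phys.*, 2004.
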